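\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\m}{\mathbf m}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfN}{\mathsf N}
\newcommand{\sfR}{\mathsf R}
\newcommand{\sfS}{\mathsf S}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ddt}{\frac{d}{dt}}

\begin{document}
\title{Nonlinear stability and hydrodynamic limit of shock waves\\
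for the Landau equation with Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that weak shock profiles of the Landau equation with Coulomb potential are asymptotically stable, up to a shift, under three-dimensional perturbations that are periodic in the transverse variables. No zero-mass condition is imposed, and the admissible size of the perturbation is independent of the shock strength. We also prove that every planar, piecewise smooth Euler flow of small oscillation with one shock is a limit of nonnegative Landau solutions, with rate $\eps^{1/2}$ in the Knudsen number $\eps$. The obstacles are the compressibility of the wave, the absence of a spectral gap, and the slow spatial decay of the profile. We overcome them with a single energy inequality, in which the shock layer is absorbed by the dissipation and the remaining waves enter through a Gronwall factor.
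\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and previous results}
We consider the Landau equation
\begin{equation}\label{landau}
\p_tF+v\cdot\nabla_xF=\eps^{-1}Q(F,F),\qquad x\in\R\times\mathbb T^2,\quad v\in\R^3,
\end{equation}
where $\mathbb T=\R/\mathbb Z$, $\eps>0$ is the Knudsen number, and
\[
Q(F_1,F_2)=\nabla_v\cdot\int_{\R^3}\varphi(v-v_*)\{F_1(v_*)\nabla F_2(v)-\nabla F_1(v_*)F_2(v)\}dv_*,\qquad
\varphi(z)=\frac1{|z|}\Big(\mathbb I-\frac{z\otimes z}{|z|^2}\Big).
\]
For small $\eps$ one expects $F$ to be close to a local Maxwellian
$M_{[\rho,u,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$
whose parameters solve the Euler equations of a monatomic gas. The elementary waves of that system are rarefaction waves, contact discontinuities and shocks.

For the hard sphere Boltzmann equation the theory of weak shocks is well developed. Profiles were constructed by Caflisch and Nicolaenko \cite{CN}. Liu and Yu \cite{LY} proved their positivity and their stability under zero-mass perturbations, and Yu \cite{Yu2} removed the zero-mass condition. The Euler limit with shocks is due to Yu \cite{Yu1}. For Riemann solutions see \cite{HWWY} and the recent works \cite{WY,CKK}. All these papers use the spectral gap of the hard sphere operator.

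For the Coulomb Landau operator there is no spectral gap. The global theory near a Maxwellian goes back to Guo \cite{Guo}. The Euler limit is known for smooth flows \cite{DYY2,LLXZ} and for rarefaction waves \cite{DYY1}. Wang, Xu, Yang and Zhong \cite{WXYZ} extended the latter result to the Vlasov-Maxwell-Landau system. Weak shock profiles were constructed by Albritton, Bedrossian and Novack \cite{ABN}. Their nonlinear stability and their behavior in the small Knudsen limit are stated as open problems by Duan, Huang, Li and Xu \cite[Section 1]{DHLX}, where the results on contact waves are also reviewed. We know of no later solution. The purpose of this paper is to solve both problems.

\subsection{Macro-micro decomposition}
Let $\mu=M_{[1,0,1]}$ and $F=\mu+\sqrt\mu f$. Set
\[
\Gamma_0(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g),\qquad
\Gamma(f,g)=\tfrac12\{\Gamma_0(f,g)+\Gamma_0(g,f)\},\qquad L=2\Gamma(\sqrt\mu,\cdot).
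\]
Then \eqref{landau} becomes $\p_tf+v\cdot\nabla_xf=\eps^{-1}\{Lf+\Gamma(f,f)\}$. Let $P$ be the orthogonal projection of $L^2_v$ onto
$\N=\ker L=\mathrm{span}\{\sqrt\mu,v\sqrt\mu,|v|^2\sqrt\mu\}$, and let $P^\perp=I-P$. We have $P\Gamma=0$. The inverse $(-L)^{-1}$ is always taken on $\N^\perp$.

We use $U=Pf\in\N$ as the vector of conserved quantities. For small $U$, let $\mu+\sqrt\mu\,\m(U)$ be the Maxwellian with $P\m(U)=U$. Then
\begin{equation}\label{m}
L\m(U)+\Gamma(\m(U),\m(U))=0,\qquad \m(U)=U+(-L)^{-1}\Gamma(U,U)+O(|U|^3).
\end{equation}
Following \cite{LY,LYYZ} we write $f=\m(U)+G$ with $PG=0$. The conservation laws are
\[
\p_tU+\sum_j\p_j\{\F_j(U)+Pv_jG\}=0,\qquad \F_j(U)=Pv_j\m(U),
\]
and the Euler system is obtained by dropping $G$. It has the entropy $\HH(U)=\int M\ln M\,dv$, where $M=\mu+\sqrt\mu\,\m(U)$, and $\HH''(0)=I$. We denote the entropy fluxes by $q_j$.

\subsection{Shock wave and its approximation}
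Let $c_s=\sqrt{5/3}$. The symmetric matrix $\F_1'(0)=Pv_1P$ has the eigenvalues $-c_s,0,0,0,c_s$. A unit eigenvector for $-c_s$ is
$r=\sqrt{3/10}\,(|v|^2/3-c_sv_1)\sqrt\mu$. Put
\[
\psi=P^\perp v_1r,\qquad \phi=(-L)^{-1}\psi,\qquad \beta=\jb{\psi,\phi}>0,\qquad
\gamma=-\jb{r,\F_1''(0)(r,r)}.
\]
The number $-\gamma$ is the derivative of the characteristic speed $u_1-\sqrt{5\theta/3}$ in the direction $r$. Hence $\gamma=2\sqrt2/3>0$. By \eqref{m},
\begin{equation}\label{gamma}
\jb{\Gamma(r,r),\phi}=-\gamma/2 .
\end{equation}

By the symmetries of \eqref{landau} it suffices to consider shocks of the first family with left state $\mu$. For small $\delta>0$, which we call the strength, the Lax shock of speed $s=-c_s-\delta$ has the right state $U_+$ determined by
\begin{equation}\label{RH}
\F_1(U_+)=sU_+,\qquad U_+=\frac{2\delta}\gamma r+O(\delta^2).
\end{equation}
Let $M_+$ be the corresponding Maxwellian. The profile will be approximated by the bimodal distribution $(1-\vartheta)\mu+\vartheta M_+$ of Mott-Smith \cite{MS}, where
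\[
\vartheta=\vartheta(y)=\frac1{1+e^{-y}},\qquad y=\frac{\delta x_1}\beta .
\]
We shall use the two functions
\begin{equation}\label{chi}
\chi(x_1)=\frac{2\delta}\gamma\,\p_1\vartheta=\frac{2\delta^2}{\beta\gamma}\vartheta(1-\vartheta),\qquad
\nu(x_1)=\frac{\delta^2}{1+\delta^2x_1^2}.
\end{equation}
Note that $\chi\le C\nu$, $\int\chi\,dx_1=2\delta/\gamma$ and $\int\nu\,dx_1=\pi\delta$.

\subsection{Notations and main results}
We write $\jb{\cdot,\cdot}$ and $|\cdot|_2$ for the inner product and norm of $L^2_v$, and $\jb v=(1+|v|^2)^{1/2}$. With $\sigma=\varphi*\mu$, let
\[
|k|_\sigma^2=\sum_{i,j}\int\sigma_{ij}\Big(\p_{v_i}k\,\p_{v_j}k+\frac{v_iv_j}4k^2\Big)dv .
\]
Let $|\cdot|_*$ be the dual norm, and let $|k|_+=|\jb vk|_\sigma$, which dominates $|k|_2$, $|k|_\sigma$ and $|k|_*$. The $L^2_x$ norms of $|\cdot|_2,|\cdot|_\sigma,|\cdot|_*$ are denoted by $\|\cdot\|,\|\cdot\|_\sigma,\|\cdot\|_*$. The spaces $H^2,H^2_\sigma,H^2_*$ include up to two derivatives in $x$ and no additional derivative in $v$. From now on $\nabla$ and $\p^\alpha$ act on $x$. A \emph{solution} is a distributional solution whose difference from the reference wave, divided by $\sqrt\mu$, lies in $C_tH^2\cap L^2_{t,\rm loc}H^2_\sigma$.

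\begin{thm}\label{mt1}
Let $\eps=1$. There are $\delta_0,\eta_0,C>0$ such that the following holds for all $\delta\in(0,\delta_0]$.

(i) Equation \eqref{landau} has a traveling wave $\bar F_\delta(x_1-st,v)\ge0$ joining $\mu$ to $M_+$. It obeys the bounds of Proposition \ref{profile}.

(ii) Let $F_0\ge0$ satisfy $\|\mu^{-1/2}(F_0-\bar F_\delta)\|_{H^2}\le\eta_0$. Then \eqref{landau} has a unique global solution $F\ge0$ with datum $F_0$. There is a $C^1$ shift $X(t)$, with $X(0)=0$, such that
\[
g(t,x,v)=\mu^{-1/2}\big\{F(t,x+(st+X(t))e_1,v)-\bar F_\delta(x_1,v)\big\}
\]
satisfies
\[
\sup_{t\ge0}\|g(t)\|_{H^2}\le C\|g(0)\|_{H^2},\qquad
\lim_{t\to\infty}\Big(\sup_x|\jb v^{-1/2}g(t,x)|_2+|\dot X(t)|\Big)=0 .
\]
\end{thm}

Next let $U^E(t,x)$, $(t,x)\in[0,T]\times\R$, be a planar Euler flow with local Maxwellian $M^E$. Assume that it is $C^4$ up to each side of a curve $x=\xi(t)$, across which it has a Lax shock of the first family. If $(\rho_-,u_-,\theta_-)$ is the left trace, the strength $\delta(t)$ is defined by $\dot\xi=u_{-,1}-\sqrt{\theta_-}\,(c_s+\delta)$. With derivatives taken away from the shock, let $\sfN\ge1$ and $\mathsf I$ satisfy
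\[
\sup_{t\le T}\|\p_x^jU^E\|_{L^2\cap L^\infty}\le\sfN^j\quad(1\le j\le4),\qquad
\mathsf I=\int_0^T\big(\|\p_xU^E\|_{L^\infty}+\|\p_xU^E\|_{L^2}^2\big)dt .
\]

\begin{thm}\label{mt2}
There is $\eta_1>0$, and for every $\delta_*>0$ there are $C_*,b_*>0$, with the following property. Suppose that $|U^E|\le\eta_1$, that $\delta(t)\ge\delta_*$, and that
\[
\sfb:=\eps^{1/2}(1+T)\,\sfN^2e^{C_*\mathsf I}\le b_* .
\]
Then \eqref{landau}, with the planar datum \eqref{datum} below, has a unique solution $F^\eps\ge0$ on $[0,T]$, and
\begin{equation}\label{rate}
\sup_{0\le t\le T}\bigg\{\Big\|\frac{F^\eps-M^E}{\sqrt\mu}\Big\|
+\sup_{|x-\xi(t)|\ge\sfb}\Big|\frac{F^\eps-M^E}{\sqrt\mu}\Big|_2\bigg\}\le C_*\sfb .
\end{equation}
In particular, for a fixed flow the error is $O(\eps^{1/2})$.
\end{thm}

\begin{cor}\label{mt3}
Let $U^R(x/t)$ be a Riemann solution with $|U^R|\le\eta_1$, consisting of a 1-shock of speed $s$ and a 3-rarefaction wave. Let $M^R$ be its Maxwellian. There are $\kappa_*,C>0$ and, for small $\eps$, solutions $F^\eps\ge0$ of \eqref{landau} such that
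\[
\big|\mu^{-1/2}(F^\eps-M^R)\big|_2\le C\big(\eps^{1/4}+\eps^{\kappa_*}/t\big)
\qquad\text{for }0<t\le\eps^{-\kappa_*},\quad|x-st|\ge\eps^{1/4}.
\]
\end{cor}

\begin{rem}\rm
The radius $\eta_0$ is independent of $\delta$, so the perturbation may be much larger than the shock. It need not be integrable in $x$. On the other hand, the shocks considered here are weak, and we prove only $X(t)=o(t)$ for the shift. Theorem \ref{mt2} concerns a single shock and well-prepared data.
\end{rem}

\begin{rem}[Strategy and sources]\rm
Our energy scheme resembles that of \cite{WXYZ}. The lowest order is estimated by the entropy of the local Maxwellian. The highest order is estimated on the distribution function itself, and the two levels carry different weights. Terms without dissipation are put into a Gronwall factor. For a rarefaction wave smoothed at width $\ell$ this factor is only a power of $1+t/\ell$, and powers of $\eps$ pay for it. This last argument, taken from \cite{WXYZ}, is how Theorem \ref{mt2} yields Corollary \ref{mt3}. Three further points are needed for a shock.

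\textbf{1.} The gradient of the layer is of order $1/\eps$ and has the unfavorable sign, so it cannot enter the Gronwall factor. We absorb it by the weighted relative entropy with shift and the sharp Poincar\'e inequality of Kang and Vasseur \cite{KV}. See \cite{KVW,WW} for small perturbations of viscous shocks and \cite{WY,CKK} for hard spheres. Our spatial weight multiplies only the fluid entropy, so it creates no growth in $v$.

\textbf{2.} The sharp inequality requires the Navier-Stokes dissipation with its exact coefficient. We recover it at the cost of one derivative of the microscopic part. This cost is paid by weighting the derivatives with a large constant, which amounts to working at a scale between the mean free path and the shock width, as in \cite{WXYZ}.

\textbf{3.} The available decay of the Coulomb profile is only stretched exponential \cite{ABN}, so its tail is not dominated by $\chi$. We control all tails by Hardy's inequality. This gives a dissipation $\int\nu|V|^2$ for the fluid perturbation $V$, which also absorbs the matching error in the layer. The leading order of the matched expansion of \cite{GX,Yu1}, with the microscopic correction of \cite{LYYZ}, is then sufficient.

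The existence of a profile is due to \cite{ABN}. We give a short independent construction because we need its precise form and its dependence on $\delta$.
\end{rem}

Section 2 states the a priori estimate, and Sections 3 and 4 prove it. Section 5 constructs the profile by weighted estimates. The main results are proved in Section 6. The Appendix contains the facts on the collision operator and the local theory.

\section{Reformulation and a priori estimate}

\subsection{Scaling and reformulation}
We measure $t$ and $x$ in units of $\eps$, so that the Knudsen number equals one. A \emph{reference wave} consists of a planar function $\hat f(t,x_1,v)=\m(\hat U)+\hat G$ with $P\hat G=0$, a speed $s(t)$ and a strength $\delta(t)>0$, all Lipschitz in $t$, together with a function $n(t,x_1)\ge0$. The function $n$ measures the gradient of the flow outside the layer. We assume
\begin{gather}
\delta+|s+c_s|+|\hat U|+n\le\eta,\qquad |\hat G|_+\le C_0(\nu+n),\label{H1}\\
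|\p_1\hat U-\chi r|+\sum_{j=2}^3|\p_1^j\hat U|+\sum_{j=1}^3|\p_1^j\hat G|_+\le C_0(\eta\nu+n),\label{H2}
\end{gather}
where $\chi,\nu$ are given by \eqref{chi} with $\delta=\delta(t)$, and $\eta$ is small. Consequently
\begin{equation}\label{fhat}
|\hat f|_+\le C\eta,\qquad |\p_1^j\hat f|_+\le C(\nu+n)\quad(1\le j\le3).
\end{equation}
The residual is
\[
\sfR=\p_t\hat f+(v_1-s)\p_1\hat f-L\hat f-\Gamma(\hat f,\hat f).
\]
Given a splitting $|P\sfR|\le R_1+R_2$, we put
\[
\mathcal R=\|\sfR\|_{H^2_*}+\|\nu^{-1/2}R_1\|,\qquad
\Lambda=\|n\|_{L^\infty}+\delta^{-1}\|n\|^2+|\dot\delta| .
\]

Let $f=\m(U)+G$ be a solution, written in the frame that moves with velocity $(s+\dot X)e_1$. Define
\[
g=f-\hat f,\qquad V=Pg=U-\hat U,\qquad h=G-\hat G,\qquad w=\jb{V,r},\qquad V^\flat=V-wr .
\]
The shift is defined by
\begin{equation}\label{shift}
\dot X=-\frac{2\gamma^2}\delta\int\chi w\,dx,\qquad X(0)=0 .
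\end{equation}
With $D_t=\p_t-(s+\dot X)\p_1$, the perturbation solves
\begin{equation}\label{g}
D_tg+v\cdot\nabla g=\sfS:=Lg+2\Gamma(\hat f,g)+\Gamma(g,g)+\dot X\p_1\hat f-\sfR .
\end{equation}

\subsection{A priori estimate}
Define
\[
\D_1=\sum_{1\le|\alpha|\le2}\|P^\perp\p^\alpha g\|_\sigma^2,\qquad
\D=\delta\dot X^2+\int\nu|V|^2dx+\|\nabla V\|_{H^1}^2+\|h\|_\sigma^2+\D_1 .
\]

\begin{prop}\label{apriori}
Given $C_0$, there are $\eta,C>0$ with the following property. If \eqref{H1}, \eqref{H2} and $\|g\|_{H^2}\le\eta$ hold on a time interval, then there is a functional $\E$ with $C^{-1}\|g\|_{H^2}^2\le\E\le C\|g\|_{H^2}^2$ and
\begin{equation}\label{main}
\ddt\E+\D\le C\big(\Lambda\E+\mathcal R^2+\|R_2\|\E^{1/2}\big).
\end{equation}
\end{prop}

In Sections 3 and 4 we work under these assumptions. No constant depends on $\delta$ or $\eta$. Put
\[
\sfe=\eta\D^{1/2}+\Lambda^{1/2}\|g\|+\mathcal R,
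\]
and let $\Err$ denote any quantity bounded by $C(\sfe\D^{1/2}+\sfe^2+\|R_2\|\|g\|)$.

The Sobolev inequality and \eqref{shift} give $|V|+|h|_2+|\dot X|\le C\eta$ and $|\dot X|\le C\delta^{1/2}\|V\|$. We also have $\nu\le\delta^2$, $\|\nu\|\le C\delta^{3/2}$ and $\|n\|^2\le\delta\Lambda$. Therefore
\begin{gather}
\|(\nu+n)V\|+|\dot X|\,\|\nu+n\|\le C\sfe,\label{basic1}\\
\int(\eta\nu+n)\big(|V|^2+|\dot X||V|\big)dx+\int|P\sfR||V|\,dx=\Err .\label{basic2}
\end{gather}
By \eqref{m}, the collision terms in $\sfS$ can be rewritten as
\[
Lh+2\Gamma(\m(U)+\hat G,h)+\Gamma(h,h)+2\Gamma(\m(U)-\m(\hat U),\hat G).
\]
Hence \eqref{tri}, \eqref{fhat} and \eqref{basic1} imply
\begin{equation}\label{S}
\|\sfS-Lh\|_*\le C\sfe,\qquad
\|D_tV\|=\|P\sfS-Pv\cdot\nabla g\|\le C(\D^{1/2}+\sfe).
\end{equation}

\section{Lower order energy estimates}
Write $\D_h=\int\jb{-Lh,h}dx$. By \eqref{coer} it is equivalent to $\|h\|_\sigma^2$.

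\begin{lem}\label{low}
There are functionals $\E_0\approx\|g\|^2$ and $\I_0$, with $|\I_0|\le C\|g\|\|\nabla g\|$, such that
\[
\ddt\Big(\E_0+\frac74\I_0\Big)+c\Big(\D_h+\int\chi|V|^2dx+\delta\dot X^2\Big)\le C\D_1^{1/2}\D^{1/2}+\Err .
\]
\end{lem}

The proof occupies this section.

\subsection{Estimate on the macroscopic component}
Let $K\ge1$ be an absolute constant, fixed in Section 3.4, and set
\[
a=1-\frac{2K\delta}\gamma\vartheta .
\]
Then $\p_1a=-K\chi$, $|a-1|\le CK\eta$ and $|\p_ta|\le CK|\dot\delta|$. The constants in $\Err$ may depend on $K$. Define
\begin{gather*}
\HH(U|\hat U)=\HH(U)-\HH(\hat U)-\HH'(\hat U)V,\qquad
\F_1(U|\hat U)=\F_1(U)-\F_1(\hat U)-\F_1'(\hat U)V,\\
q_j(U|\hat U)=q_j(U)-q_j(\hat U)-\HH'(\hat U)(\F_j(U)-\F_j(\hat U)),\qquad Y=\HH'(U)-\HH'(\hat U).
\end{gather*}
The conserved quantities satisfy
\begin{equation}\label{Uhat}
D_tU+\sum_j\p_j(\F_j(U)+Pv_jG)=0,\qquad
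D_t\hat U+\p_1(\F_1(\hat U)+Pv_1\hat G)=P\sfR-\dot X\p_1\hat U .
\end{equation}
The relative entropy identity \cite{Daf}, with $\HH''=\HH''(\hat U)$, reads
\begin{align}
D_t\HH(U|\hat U)+\sum_j\p_jq_j(U|\hat U)
={}&-\p_1\hat U\cdot\HH''\F_1(U|\hat U)+\dot X\,\HH''V\cdot\p_1\hat U-Y\cdot P(v\cdot\nabla h)\notag\\
&-(Y-\HH''V)\cdot Pv_1\p_1\hat G-\HH''V\cdot P\sfR .\label{ent}
\end{align}
We multiply by $a$ and integrate in $x$. The derivatives of $a$ produce
\[
\int\p_ta\,\HH(U|\hat U)\,dx-K\int\chi\big\{q_1(U|\hat U)-(s+\dot X)\HH(U|\hat U)\big\}dx .
\]
The first integral is $\Err$. The expression in braces equals $\frac12\jb{(v_1+c_s)V,V}+O(\eta|V|^2)$, and $\jb{(v_1+c_s)V,V}\ge c_s|V^\flat|^2$.

By \eqref{H2} and \eqref{basic2}, in the first two terms on the right of \eqref{ent} we may replace $\p_1\hat U$ by $\chi r$, $a\HH''$ by $I$, and $\F_1(U|\hat U)$ by $\frac12\F_1''(0)(V,V)$. These two terms contribute at most
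\[
\frac\gamma2\int\chi w^2dx+C_1\int\chi|V^\flat||V|\,dx+\dot X\int\chi w\,dx+\Err,
\]
where $C_1$ is an absolute constant.

In the third term we integrate by parts. Since $\nabla Y=\nabla V+O(\eta|\nabla V|+(\nu+n)|V|)$, \eqref{basic1} shows that it contributes $\int\jb{v\cdot\nabla V,h}dx+\Err$. The last two terms are $\Err$ by \eqref{H2} and \eqref{basic2}. Using \eqref{shift}, we obtain
\begin{multline}\label{macro}
\ddt\int a\HH(U|\hat U)dx+\frac{c_sK}2\int\chi|V^\flat|^2dx+\frac{2\gamma^2}\delta\Big(\int\chi w\,dx\Big)^2\\
\le\frac\gamma2\int\chi w^2dx+C_1\int\chi|V^\flat||V|dx+\int\jb{v\cdot\nabla V,h}dx+\Err .
\end{multline}

\subsection{Estimate on the microscopic component}
We have $g=V+h+d$, where $d=\m(U)-\m(\hat U)-V\in\N^\perp$. Since $\m'(0)=I$,
\[
|\p d|_+\le C\big(\eta|\p V|+|V||\p\hat U|\big)\qquad\text{for }\p=\nabla\text{ or }D_t .
\]
By \eqref{Uhat}, $|D_t\hat U|\le C(\nu+n+|P\sfR|)$. So \eqref{basic1} and \eqref{S} give $\|D_td\|_*+\|v\cdot\nabla d\|_*\le C\sfe$. Applying $P^\perp$ to \eqref{g}, we find
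\[
D_th+P^\perp v\cdot\nabla h+P^\perp v\cdot\nabla V=Lh+e,\qquad\|e\|_*\le C\sfe .
\]
We test this equation with $h$ and get
\begin{equation}\label{micro}
\frac12\ddt\|h\|^2+\D_h=-\int\jb{v\cdot\nabla V,h}dx+\Err .
\end{equation}
The coupling terms in \eqref{macro} and \eqref{micro} cancel. We set
\[
\E_0=\int a\HH(U|\hat U)dx+\tfrac12\|h\|^2\approx\|V\|^2+\|h\|^2\approx\|g\|^2 .
\]

\subsection{Recovery of the viscous dissipation}
Define
\[
\Phi=(-L)^{-1}P^\perp v\cdot\nabla V,\qquad
\D_{NS}=\int\jb{-L\Phi,\Phi}dx,\qquad \I_0=\int\jb{P^\perp g,\Phi}dx .
\]
The function $\Phi$ is a combination of finitely many fixed functions of $v$, which decay like Gaussians by Lemma \ref{coll}. The coefficients are the components of $\nabla V$. Test \eqref{g} with $\Phi$. In $\int\jb{P^\perp g,D_t\Phi}dx$, move the gradient from $D_tV$ to $P^\perp g$. This gives
\begin{equation}\label{cross}
\ddt\I_0+\D_{NS}\le\int\jb{\sfS,\Phi}dx+C\|\nabla P^\perp g\|_\sigma\big(\|\nabla g\|_\sigma+\|P\sfS\|\big).
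\end{equation}
Since $-L$ is symmetric and nonnegative, $2\int\jb{Lh,\Phi}dx\le\D_h+\D_{NS}$. Together with \eqref{S} this yields
\begin{equation}\label{NS}
2\ddt\I_0+\D_{NS}\le\D_h+C\D_1^{1/2}\D^{1/2}+\Err .
\end{equation}

\subsection{Absorption of the compressive term}
Let $V_0(x_1)$ and $w_0(x_1)$ be the averages of $V$ and $w$ over $\mathbb T^2$. On $\N$ consider the nonnegative symmetric form
\[
\mathsf B(V_1,V_2)=\jb{(-L)^{-1}P^\perp v_1V_1,P^\perp v_1V_2},\qquad \mathsf B(r,r)=\beta .
\]
Put $\tilde w=\beta^{-1}\mathsf B(V_0,r)$, so that $|\tilde w-w_0|\le C|V_0^\flat|$. The transverse Fourier modes are orthogonal for $\D_{NS}$. Hence, by the Cauchy-Schwarz inequality for $\mathsf B$,
\[
\D_{NS}\ge\int\mathsf B(\p_1V_0,\p_1V_0)dx_1\ge\beta\int|\p_1\tilde w|^2dx_1
=\delta\int_0^1\vartheta(1-\vartheta)|\p_\vartheta\tilde w|^2d\vartheta .
\]
Since $\chi\,dx_1=(2\delta/\gamma)d\vartheta$, inequality \eqref{poincare} gives
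\[
\D_{NS}\ge\gamma\int\chi\tilde w^2dx_1-\frac{\gamma^2}{2\delta}\Big(\int\chi\tilde w\,dx_1\Big)^2 .
\]
Moreover, $\int\chi|w-w_0|^2dx\le C\delta^2\|\nabla V\|^2=\Err$ by the Poincar\'e inequality on $\mathbb T^2$. Therefore
\begin{equation}\label{sharp}
\frac78\D_{NS}\ge\frac{3\gamma}4\int\chi w^2dx-\frac{\gamma^2}\delta\Big(\int\chi w\,dx\Big)^2-C_2\int\chi|V^\flat|^2dx-\Err,
\end{equation}
with an absolute constant $C_2$.

Now add \eqref{macro}, \eqref{micro} and $\frac78\times$\eqref{NS}, and insert \eqref{sharp}. The dissipation that remains is
\[
\frac18\D_h+\frac{\delta\dot X^2}{4\gamma^2}
+\int\chi\Big\{\frac\gamma4w^2+\Big(\frac{c_sK}2-C_2\Big)|V^\flat|^2-C_1|V^\flat||V|\Big\}dx .
\]
We fix $K$ so large that the expression in braces is at least $c|V|^2$. This proves Lemma \ref{low}. \qed

\section{High order energy estimates}

\subsection{Estimate on derivatives of $g$}
\begin{lem}\label{high}
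For $1\le|\alpha|\le2$ we have $\|\p^\alpha(\sfS-Lg)\|_*\le C\sfe$. Consequently
\[
\ddt\sum_{1\le|\alpha|\le2}\|\p^\alpha g\|^2+c\D_1\le\Err .
\]
\end{lem}
\begin{proof}
Note that $|g|_\sigma\le C(|V|+|h|_\sigma)$, and that $\|\p^\alpha g\|_\sigma\le C\D^{1/2}$ for $1\le|\alpha|\le2$. By \eqref{tri}, \eqref{fhat} and \eqref{basic1},
\[
\|\p^\alpha\Gamma(\hat f,g)\|_*+|\dot X|\|\p^\alpha\p_1\hat f\|_*+\|\p^\alpha\sfR\|_*\le C\sfe .
\]
For the quadratic term we use \eqref{tri} and the embeddings $H^2\subset L^\infty$, $H^1\subset L^4$ in $x$. We have
\[
\|\Gamma_0(g,\p^\alpha g)\|_*+\|\Gamma_0(\p_ig,\p_jg)\|_*\le C\|g\|_{H^2}\D^{1/2}.
\]
Since $\|g\|_{H^2_\sigma}\le C(\eta+\D^{1/2})$, we also have
\[
\|\Gamma_0(\p^\alpha g,g)\|_*\le C\|\jb v^{-1/2}\p^\alpha g\|\,\|g\|_{H^2_\sigma}
\le C\min\{\eta,\D^{1/2}\}(\eta+\D^{1/2})\le C\eta\D^{1/2}.
\]
This proves the first claim. The second follows by testing $\p^\alpha$\eqref{g} with $\p^\alpha g$ and using \eqref{coer}.
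\end{proof}

\subsection{Estimate on derivatives of $V$}
The next lemma is the usual macroscopic estimate, compare \cite{Guo}.

\begin{lem}\label{hypo}
There is a functional $\I_1$ with $|\I_1|\le C\|g\|_{H^1}\|\nabla g\|_{H^1}$ such that
\[
\ddt\I_1+c\|\nabla V\|_{H^1}^2\le C(\D_h+\D_1)+\Err .
\]
\end{lem}
\begin{proof}
Write $V=\{\varrho+\mathbf u\cdot v+\frac12\Theta(|v|^2-3)\}\sqrt\mu$. Then
\[
P^\perp v\cdot\nabla V=\Big\{\sum_{i,j}\big(v_iv_j-\tfrac13|v|^2\delta_{ij}\big)\p_i\mathbf u_j+\tfrac12(|v|^2-5)v\cdot\nabla\Theta\Big\}\sqrt\mu .
\]
Integration by parts gives
$\|\nabla\mathbf u+\nabla\mathbf u^T-\frac23(\nabla\cdot\mathbf u)\mathbb I\|^2\ge2\|\nabla\mathbf u\|^2$.
Hence $\D_{NS}\ge c\|\nabla(\mathbf u,\Theta)\|^2$. The mass and momentum components of \eqref{g} are
\[
D_t\varrho+\nabla\cdot\mathbf u=O(|\sfS|_*),\qquad
D_t\mathbf u+\nabla(\varrho+\Theta)=O(|\nabla P^\perp g|_\sigma+|\sfS|_*).
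\]
They imply
\[
\ddt\int\mathbf u\cdot\nabla\varrho\,dx+\frac12\|\nabla\varrho\|^2
\le C\big(\|\nabla(\mathbf u,\Theta)\|^2+\|\nabla P^\perp g\|_\sigma^2+\|\sfS\|_*^2\big).
\]
Adding a small multiple of this to \eqref{cross}, we obtain a functional $\I(g)=O(\|g\|\|\nabla g\|)$ with
\[
\ddt\I(g)+c\|\nabla Pg\|^2\le C\big(\|\nabla P^\perp g\|_\sigma^2+\|\sfS\|_*^2\big).
\]
Only the equation $D_tg+v\cdot\nabla g=\sfS$ was used, so the same inequality holds for $\p_jg$ with source $\p_j\sfS$. By \eqref{S} and Lemma \ref{high}, $\|\sfS\|_*^2+\|\nabla\sfS\|_*^2\le C(\D_h+\D_1+\sfe^2)$. Take $\I_1=\I(g)+\sum_j\I(\p_jg)$.
\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
Add a small fixed multiple $\kappa_1$ of Lemma \ref{hypo} to Lemma \ref{low}. By Hardy's inequality \eqref{hardy}, $\int\nu|V|^2dx$ is controlled by the resulting dissipation. After Young's inequality we get
\[
\ddt\Big(\E_0+\frac74\I_0+\kappa_1\I_1\Big)+c\D\le C\D_1+\Err .
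\]
Next add a large fixed multiple $K_1$ of Lemma \ref{high}. This absorbs $C\D_1$, and it makes
\[
\E_0+\frac74\I_0+\kappa_1\I_1+K_1\sum_{1\le|\alpha|\le2}\|\p^\alpha g\|^2
\]
equivalent to $\|g\|_{H^2}^2$. Finally,
\[
\Err\le\Big(C\eta+\frac c4\Big)\D+C\big(\Lambda\|g\|^2+\mathcal R^2+\|R_2\|\|g\|\big).
\]
We choose $\eta$ small and multiply by a constant to obtain \eqref{main}. \qed

\section{Weighted estimates and the shock profile}
In this section $x=x_1$, $y=\delta x/\beta$, $A=v_1+c_s+\delta$ and $\omega=e^{|v|^2/8}$. A profile $\mu+\sqrt\mu\bar f$ solves $A\p_x\bar f=L\bar f+\Gamma(\bar f,\bar f)$.

\begin{prop}\label{profile}
There are $c,C>0$ such that for small $\delta$ there is a profile
$\bar F_\delta=(1-\vartheta)\mu+\vartheta M_++\sqrt\mu\,\tilde f_\delta(y,v)$ with
\begin{equation}\label{prof1}
|\omega^{1/2}\p_y^j\tilde f_\delta|_\sigma\le C\delta^2e^{-c|y|^{1/2}},\qquad j\le3 .
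\end{equation}
For $\delta,\delta'\ge\delta_*>0$,
\begin{equation}\label{prof2}
|\omega^{1/4}\p_y^j(\tilde f_\delta-\tilde f_{\delta'})|_\sigma\le C(\delta_*)|\delta-\delta'|e^{-c|y|^{1/2}},\qquad j\le2 .
\end{equation}
\end{prop}

\subsection{Weighted estimates for the linear problem}
Let $\varpi=e^{\kappa\jb y^{1/2}}$, where $\kappa>0$ is a small constant. Define
\[
\|k\|_{\mathcal Y}^2=\sum_{j\le4}\int\big(\varpi^2|\p_y^jk|_\sigma^2+|\omega\p_y^jk|_\sigma^2\big)dy,
\]
and define $\|\cdot\|_{\mathcal Z}$ in the same way with $|\cdot|_*$ in place of $|\cdot|_\sigma$.

\begin{lem}\label{linear}
Let $S\in\mathcal Z$ with $PS=0$. The problem
\[
A\p_xf-Lf=S,\qquad PAf=0
\]
has a unique solution with $|f|_\sigma\in L^2_y$. Write $f=zr+k$ with $z=\beta^{-1}\jb{A\phi,f}$, and set $\mathsf TS=k$. Then
\begin{equation}\label{zk}
\|\mathsf TS\|_{\mathcal Y}\le C\|S\|_{\mathcal Z},\qquad
\p_yz-z=\jb{k,r}+\delta^{-1}\jb{S,\phi},
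\end{equation}
where $C$ is independent of $\delta$.
\end{lem}
\begin{proof}
The coefficients are constant in $x$, so it suffices to treat $j=0$.

\textbf{Step 1.} The matrix $A_0=PAP$ has the eigenvalue $\delta$ on $r$, and its other eigenvalues exceed $c_s$. Let $h=P^\perp f$. The constraint $PAf=0$ says that $Pf=-A_0^{-1}PAh$. So the problem is equivalent to
\begin{equation}\label{red}
\mathcal A\p_xh-Lh=S,\qquad \mathcal A=P^\perp AP^\perp-P^\perp AA_0^{-1}PAP^\perp .
\end{equation}
The operator $\mathcal A$ is symmetric, and
\begin{equation}\label{calA}
|\jb{\math cal Ah,h}|\le C\delta^{-1}|h|_\sigma^2+C|\jb v^{1/2}h|_2^2 .
\end{equation}
Testing \eqref{red} with $h$ gives $\int|h|_\sigma^2dy\le C\int|S|_*^2dy$. Existence and uniqueness follow as explained after Lemma \ref{coll}.

\textbf{Step 2.} Write $Pf=w r+p$ with $p\perp r$. Then $|p|\le C|h|_\sigma$ and $\delta w=-\jb{\psi,h}$. Since $\jb{A\phi,r}=\beta$, we have
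\[
k=h+p-\beta^{-1}\jb{A\phi,h+p}r .
\]
Thus $k$ does not contain the large component $w$, and $|k|_\sigma\le C|h|_\sigma$. Testing the equation for $f$ with $\phi$ gives
\[
\beta\p_xz+\jb{\psi,h}=\jb{S,\phi}.
\]
Since $w=z+\jb{k,r}$, this is the identity in \eqref{zk}. It also shows that $|\p_xz|\le C(|S|_*+|h|_\sigma)$. Now test
\[
A\p_xk-Lk=S-(\p_xz)Ar
\]
with $\omega^2k$. By \eqref{wcoer} and Step 1,
\[
\int\big(|\omega k|_\sigma^2+|\omega h|_\sigma^2\big)dy\le C\int|\omega S|_*^2dy .
\]

\textbf{Step 3.} Test \eqref{red} with $\varpi^2h$, first with bounded truncations of $\varpi$. We have $|\p_x\varpi|\le C\kappa\delta\jb y^{-1/2}\varpi$. Distinguishing whether or not $\jb y^{1/2}\ge\jb v^2$, we see that for small $\kappa$
\[
\varpi^2\jb y^{-1/2}\jb v\le\varpi^2\jb v^{-1}+C\omega^2\jb v^{-1}.
\]
By \eqref{calA} and \eqref{norm}, the commutator term is therefore at most
$C\kappa\int\varpi^2|h|_\sigma^2dy+C\int|\omega h|_\sigma^2dy$.
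The first integral is absorbed when $\kappa$ is small, and the second was bounded in Step 2.
\end{proof}

\subsection{Proof of Proposition \ref{profile}}
Let $f_+=\m(U_+)=(2\delta/\gamma)r+O(\delta^2)$ and $\bar f=\vartheta f_++\tilde f$. By \eqref{m}, the profile equation becomes $A\p_x\tilde f-L\tilde f=S(\tilde f)$, where
\[
S(\tilde f)=S_0+2\vartheta\Gamma(f_+,\tilde f)+\Gamma(\tilde f,\tilde f),\qquad
S_0=-\vartheta(1-\vartheta)\Big\{\frac\delta\beta Af_++\Gamma(f_+,f_+)\Big\}.
\]
The Rankine-Hugoniot relation \eqref{RH} means $PAf_+=0$, so $PS(\tilde f)=0$. By \eqref{gamma},
\begin{equation}\label{cancel}
\jb{S_0,\phi}=O(\delta^3)\vartheta(1-\vartheta),\qquad 2\jb{\Gamma(f_+,r),\phi}=-2\delta+O(\delta^2).
\end{equation}

We look for $\tilde f=zr+k$, and measure pairs by $\|(z,k)\|=\|zr\|_{\mathcal Y}+\|k\|_{\mathcal Y}$. In view of \eqref{zk}, we solve
\begin{equation}\label{fix}
k=\mathsf TS(zr+k),\qquad \p_yz-(1-2\vartheta)z=\mathsf j(z,k),
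\end{equation}
where
\[
\mathsf j(z,k)=\jb{k,r}+\delta^{-1}\jb{S(zr+k),\phi}+2\vartheta z .
\]
The differential operator in \eqref{fix} has the right inverse
\[
(\mathsf Jb)(y)=\int_0^y\frac{\vartheta'(y)}{\vartheta'(y')}\,b(y')\,dy' .
\]
Its kernel is bounded by $4e^{-|y-y'|}$, so $\mathsf J$ is bounded on $H^4_y$ with weight $\varpi$.

Consider the ball $\|(z,k)\|\le C_3\delta^2$, with $\delta$ small depending on $C_3$. By \eqref{tri} and the Sobolev inequality in $y$, $\Gamma$ maps $\mathcal Y\times\mathcal Y$ boundedly into $\mathcal Z$. Hence on this ball $\|S\|_{\mathcal Z}\le C\delta^2$, and $S$ has Lipschitz constant $C\delta$. By \eqref{cancel}, the weighted $H^4_y$ norm of $\mathsf j$ is at most $C(\delta^2+\|k\|_{\mathcal Y})$. Its Lipschitz constant is $C$ in $k$ and $C(1+C_3)\delta$ in $z$. Here $C$ is independent of $C_3$. It follows that the map
\[
(z,k)\mapsto\big(\mathsf J\mathsf j(z,k^*),\,k^*\big),\qquad k^*=\mathsf TS(zr+k),
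\]
preserves the ball when $C_3$ is large, and has Lipschitz constant $O(\delta)$.

Let $(z,k)$ be its fixed point. Let $z^\sharp r+k$ be the solution given by Lemma \ref{linear} for the source $S(zr+k)$. Both $z$ and $z^\sharp$ are $L^2$ solutions of the differential equation in \eqref{zk}, so $z=z^\sharp$. Thus $\tilde f=zr+k$ yields a profile with $\|\tilde f\|_{\mathcal Y}\le C\delta^2$. The Sobolev inequality and $|\omega^{1/2}k|_\sigma^2\le C|k|_\sigma|\omega k|_\sigma$ give \eqref{prof1}.

For \eqref{prof2}, let $\mathcal Y',\mathcal Z'$ be defined with three derivatives and the weights $\varpi^{1/4},\omega^{1/2}$. Lemma \ref{linear} and the contraction estimate hold in these spaces with the same proof. In the variable $y$, changing $\delta$ to $\delta'$ in \eqref{red} creates the source
$\beta^{-1}(\delta\mathcal A_\delta-\delta'\mathcal A_{\delta'})\p_yh$.
Its $\mathcal Z'$ norm is at most $C(\delta_*)|\delta-\delta'|\|h\|_{\mathcal Y}$, because the stronger weights absorb the factor $v_1$. The vector $f_+$ and the finite rank map $h\mapsto k-h$ are smooth in $\delta$. So on the ball the contraction is Lipschitz in $\delta$ for the $\mathcal Y'$ norm, and the same is then true of its fixed point. Interpolating between the two weights gives \eqref{prof2}. \qed

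\subsection{General left states}
The Coulomb operator commutes with translations and dilations of $v$. Hence
\begin{equation}\label{general}
\rho\theta^{-3/2}\,\bar F_\delta\big(\rho\theta^{-2}x,\ \theta^{-1/2}(v-u)\big)
\end{equation}
is a profile with left state $M_{[\rho,u,\theta]}$ and speed $u_1-\sqrt\theta(c_s+\delta)$. Let $U_\pm$ be its end states, and write it as $\mu+\sqrt\mu\bar f$ with $\bar f=\m(\bar U)+\bar G$.

If $U_-$ is small, the weight $\omega^{1/2}$ in \eqref{prof1} absorbs the change of Maxwellian. So $\bar f$ equals $(1-\vartheta)\m(U_-)+\vartheta\m(U_+)$, with $\vartheta$ evaluated at $\rho\theta^{-2}y$, up to a term of size $C\delta^2e^{-c|y|^{1/2}}$ in $|\cdot|_+$. The same is true for three $y$-derivatives. Moreover,
\begin{gather*}
U_+-U_-=\frac{2\delta}\gamma\big\{r+O(\delta+|U_-|)\big\},\\
(1-\vartheta)\m(U_-)+\vartheta\m(U_+)-\m\big((1-\vartheta)U_-+\vartheta U_+\big)=O\big(\delta^2\vartheta(1-\vartheta)\big).
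\end{gather*}
Each $x$-derivative gains a factor $\delta$. Therefore, with an absolute constant $C$,
\begin{equation}\label{barbounds}
|\bar G|_+\le C\nu,\qquad
|\p_x\bar U-\chi r|+\sum_{j=2}^3|\p_x^j\bar U|+\sum_{j=1}^3|\p_x^j\bar G|_+\le C(\delta+|U_-|)\nu .
\end{equation}

\section{Stability and convergence rate}

\subsection{Proof of Theorem \ref{mt1}}
Take the profile itself as the reference wave. By \eqref{barbounds}, conditions \eqref{H1} and \eqref{H2} hold with $n=0$ when $\delta_0$ is small. Also $\sfR=0$ and $\Lambda=0$. Proposition \ref{apriori} gives $\ddt\E+\D\le0$ as long as $\|g\|_{H^2}\le\eta$. If $\eta_0$ is small, Lemma \ref{local} and a continuity argument yield a unique global solution $F\ge0$ with
\[
\sup_{t\ge0}\|g\|_{H^2}^2+\int_0^\infty\D\,dt\le C\|g(0)\|_{H^2}^2 .
\]

Let $\mathcal G=\sum_{1\le|\alpha|\le2}\|\jb v^{-1/2}\p^\alpha g\|^2$. By \eqref{norm}, $\mathcal G\le C\D$. Testing $\p^\alpha$\eqref{g} with $\jb v^{-1}\p^\alpha g$ and using Lemma \ref{high}, we also get $|\ddt\mathcal G|\le C\D$. Hence $\mathcal G(t)\to0$. Treating the transverse mean and its complement separately, we have
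\[
\sup_x|\jb v^{-1/2}g|_2^2\le C\|g\|_{H^2}\,\mathcal G^{1/2}\to0 .
\]
Then $|\dot X|\le C\|V\|_{L^\infty}\to0$. This proves (ii).

The sign of $\bar F_\delta$ has not been used so far. Apply (ii) to $F_0=(1-\vartheta)\mu+\vartheta M_+>0$, whose distance from $\bar F_\delta$ is $O(\delta^{3/2})$ by \eqref{prof1}. Then $\bar F_\delta$ is a limit of nonnegative functions. This completes the proof of (i). \qed

\subsection{Proof of Theorem \ref{mt2}}
Constants may now depend on $\delta_*$. We use the scaled variables centered at the shock, so that $0\le t\le T/\eps$, and we set
\[
Z(t,x)=U^E(\eps t,\xi(\eps t)+\eps x),\qquad Z_\pm(t)=Z(t,0\pm),\qquad s(t)=\dot\xi(\eps t).
\]
For $x\ne0$ we have $\p_tZ+(\F_1'(Z)-s)\p_xZ=0$, and
\begin{equation}\label{Z}
|\p_x^jZ|\le(\eps\sfN)^j,\qquad\|\p_x^jZ\|\le\eps^{-1/2}(\eps\sfN)^j\qquad(1\le j\le4).
\end{equation}
The equation and the Rankine-Hugoniot relation give $|\dot Z_\pm|+|\dot\delta|\le C\|\p_xZ\|_{L^\infty}$. Note that $\eps\sfN\le\sfb^2$ is small.

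\medskip\noindent\textbf{Step 1.} \emph{The reference wave.}
Let $\mu+\sqrt\mu\bar f(t)$ be the profile \eqref{general} joining $Z_-(t)$ to $Z_+(t)$. Put $f^{in}=\bar f-\m(Z_\pm)$ for $\pm x>0$. Differentiating \eqref{general} in $(\rho,u,\theta)$ produces $x\p_x$, $\nabla_v$ and $v\cdot\nabla_v$, which are controlled by \eqref{prof1} and \eqref{norm}. Together with \eqref{prof2}, this gives
\begin{equation}\label{in}
|\p_x^jf^{in}|_+\le Ce^{-c|x|^{1/2}}\ \ (j\le3),\qquad
|\p_x^j\p_tf^{in}|_*\le C\eps\sfN e^{-c|x|^{1/2}}\ \ (j\le2).
\end{equation}

For $x\ne0$ define the microscopic correction $G_1\in\N^\perp$ by
\[
LG_1+2\Gamma(\m(Z),G_1)=\big(\p_t+(v_1-s)\p_x\big)\m(Z)=\big\{v_1\m'(Z)-\m'(Z)\F_1'(Z)\big\}\p_xZ .
\]
The right side lies in $\N^\perp$. By Lemma \ref{coll} and a Neumann series, $G_1=\mathsf G(Z)\p_xZ$, where $\mathsf G$ is smooth near $0$ for the norm $|\omega\,\cdot|_\sigma$. Let $\zeta$ be smooth with $0\le\zeta\le1$, $\zeta=0$ for $|x|\le1$ and $\zeta=1$ for $|x|\ge2$. Define
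\[
f^{out}=\m(Z)+G_1-\m(Z_\pm),\qquad \hat f=\bar f+\zeta f^{out}.
\]
Then $|f^{out}|_+\le C\eps\sfN\jb x$, and the derivatives of $f^{out}$ that occur below are $O(\eps\sfN)$.

We have $\hat U=\bar U+\zeta(Z-Z_\pm)$ and
\[
\hat G=\bar G+\zeta G_1+\big\{\m(\bar U)+\zeta(\m(Z)-\m(Z_\pm))-\m(\hat U)\big\}.
\]
The term in braces is $O(\eps\sfN)$ for $|x|\le2$. For $|x|\ge2$ it is a second difference of $\m$, of size $|\bar U-Z_\pm||Z-Z_\pm|$. So this term and its first three derivatives are bounded by $C\eps\sfN\jb x^{-2}$, which is at most $\eta\nu$ when $b_*$ is small. The same bound holds for all terms containing a derivative of $\zeta$. By \eqref{barbounds}, conditions \eqref{H1} and \eqref{H2} hold with
\[
n=\sum_{j=1}^4|\p_x^jZ|
\]
and an absolute constant $C_0$, provided $\eta_1$ is smaller than an absolute constant. By \eqref{Z},
\begin{equation}\label{Lam}
\int_0^{T/\eps}\Lambda\,dt\le C\big(\mathsf I+T\eps\sfN^2+T\eps^2\sfN^4\big)\le C(\mathsf I+1).
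\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{The residual.}
For $|x|\le2$ the profile equation gives $|\p_x^j\sfR|_*\le C\eps\sfN$ for $j\le2$. For $|x|\ge2$ we have $\hat f=\m(Z_\pm)+f^{in}+f^{out}$, and bilinearity gives the identity
\[
\sfR=\big\{\p_tf^{in}-2\Gamma(f^{in},f^{out})\big\}+\big\{(\p_t+(v_1-s)\p_x)G_1-\Gamma(G_1,G_1)\big\}.
\]
By \eqref{in}, the first group and its first two derivatives are $O(\eps\sfN\jb x^{-2})$ in $|\cdot|_*$. The second group is $O(|\p_x^2Z|+|\p_xZ|^2)$, and its $H^2_*$ norm is $O(\eps^{3/2}\sfN^2)$ by \eqref{Z}. We put the second group into $R_2$ and everything else into $R_1$. Then
\begin{equation}\label{res}
\mathcal R\le C\big(\eps\sfN+\eps^{3/2}\sfN^2\big),\qquad\|R_2\|\le C\eps^{3/2}\sfN^2 .
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{The datum and the energy bound.}
With $\zeta_1=\zeta(\eps^{1/4}x)$, we take, in the scaled variable,
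\begin{equation}\label{datum}
F_0=(1-\zeta_1)\big(\mu+\sqrt\mu\bar f(0)\big)+\zeta_1\big(\mu+\sqrt\mu\,\m(Z(0))\big).
\end{equation}
This is nonnegative by Theorem \ref{mt1}(i). We have
\[
g(0)=-\zeta_1f^{in}+(\zeta_1-\zeta)(\m(Z)-\m(Z_\pm))-\zeta G_1,
\]
so $\|g(0)\|_{H^2}\le C(\eps+\eps^{5/8}\sfN+\eps^{1/2}\sfN)$. By \eqref{main}, \eqref{res} and Young's inequality,
\[
\ddt\E+\D\le C\Big(\Lambda+\frac\eps{1+T}\Big)\E+C(1+T)\eps^2\sfN^4
\]
as long as $\|g\|_{H^2}\le\eta$. Gronwall's inequality and \eqref{Lam} give
\begin{equation}\label{Ebound}
\E(t)+\int_0^t\D\,dt'\le C\eps(1+T)^2\sfN^4e^{C\mathsf I}\le C\sfb^2
\end{equation}
for large $C_*$. If $b_*$ is small, this improves the a priori assumption. By Lemma \ref{local}, the solution exists up to time $T/\eps$, is nonnegative and satisfies \eqref{Ebound}. It is planar by uniqueness.

\medskip\noindent\textbf{Step 4.} \emph{The original variables.}
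By \eqref{Ebound}, $\sup_x|g|_2\le C\sfb$, and the $L^2$ norm of $g$ in the original variable is at most $C\eps^{1/2}\sfb$. The physical shift satisfies
\[
|\eps X|\le\eps(T/\eps)^{1/2}\Big(\int\dot X^2dt\Big)^{1/2}\le C(\eps T)^{1/2}\sfb\le C\sfb^2/\sfN .
\]
Translating $U^E$ by $\eps X$ changes it by at most $C(|\eps X|^{1/2}+\sfN|\eps X|)\le C\sfb$ in $L^2$. At distance at least $\sfb$ from the shock, the pointwise change is at most $\sfN|\eps X|\le C\sfb$. Finally, in the scaled variable,
\[
|\hat f-\m(Z)|_2\le Ce^{-c|x|^{1/2}}+C|\p_xZ| .
\]
In the original variable this has $L^2$ norm at most $C(\eps^{1/2}+\eps\sfN)$. It is also at most $C\sfb$ at distance $\sfb/2$ or more from the shock, since $\sfb/\eps\ge\eps^{-1/2}$. Adding these bounds proves \eqref{rate}. \qed

\subsection{Proof of Corollary \ref{mt3}}
Let $\lambda_m<\lambda_r$ be the values of the third characteristic speed at the two edges of the rarefaction wave. Let $\lambda(t,x)$ solve $\p_t\lambda+\lambda\p_x\lambda=0$ with datum
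\[
\lambda_0(x)=\lambda_m+(\lambda_r-\lambda_m)\zeta_0(x/\ell),\qquad0<\ell\le1,
\]
where $\zeta_0$ is smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Replace the rarefaction wave by the simple wave with characteristic speed $\lambda$. This wave is constant for $x\le\lambda_mt$, and $s<\lambda_m$. So together with the shock it forms an exact Euler flow $U^E$ that takes the same values as $U^R$.

Along the characteristic $x=x_0+t\lambda_0(x_0)$ we have $\p_x=(1+t\lambda_0')^{-1}\p_{x_0}$. Hence
\[
0\le\p_x\lambda\le\frac C{\ell+t},\qquad\|\p_x\lambda\|_{L^1}\le C,\qquad
|\p_x^j\lambda|\le C\ell^{-j}(1+t/\ell)^j,\qquad|U^E-U^R|\le\frac{C\ell}t .
\]
The derivatives are supported in an interval of length $C(1+t)$. So we may take
\[
\mathsf I\le C\ln(1+T/\ell),\qquad\sfN\le C(1+T)^2\ell^{-2}.
\]
In particular the factor $e^{C_*\mathsf I}$ grows only polynomially. For $\ell=\eps^{\kappa_*}$ and $T=\eps^{-\kappa_*}$ we obtain $\sfb\le C\eps^{1/2-C\kappa_*}$. This is at most $\eps^{1/4}$ if first $\kappa_*$ and then $\eps$ are chosen small. Theorem \ref{mt2} now gives the result. \qed

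\appendix
\section{Appendix}

\subsection{The collision operator}
The following estimates are taken from \cite{Guo,SG}. They are also recorded in the appendix of \cite{WXYZ}.

\begin{lem}\label{coll}
Let $\omega_q=e^{q|v|^2}$ with $0\le q\le1/8$. Then
\begin{gather}
|k|_\sigma\approx|\jb v^{-1/2}k|_2+|\jb v^{-3/2}\nabla_vk|_2+|\jb v^{-3/2}v\times\nabla_vk|_2,\label{norm}\\
|\omega_q\Gamma_0(k_1,k_2)|_*\le C|\jb v^{-1/2}k_1|_2\,|\omega_qk_2|_\sigma .\label{tri}
\end{gather}
The operator $L$ is symmetric, and
\begin{gather}
-\jb{Lk,k}\ge c|P^\perp k|_\sigma^2,\qquad
-\jb{\Gamma_0(\sqrt\mu,k),k}\ge|k|_\sigma^2-C|k|_2^2,\label{coer}\\
-\jb{Lk,\omega_q^2k}\ge c|\omega_qk|_\sigma^2-C|\mathbf 1_{|v|\le C}\,k|_2^2 .\label{wcoer}
\end{gather}
In particular, $|\omega_qL^{-1}S|_\sigma\le C|\omega_qS|_*$ whenever $PS=0$.
\end{lem}

Each linear problem in this paper consists of $-L$ and a skew-symmetric transport term, which is local in $v$ up to an operator of finite rank. To construct a solution, add the damping $\varsigma\jb v$, apply the Lax-Milgram theorem at each spatial frequency (or its parabolic version), and let $\varsigma\to0$ using the energy bound. To justify the energy identities, and hence uniqueness, mollify in $x$ and multiply the test function by a smooth radial cutoff in $v/R$. This cutoff commutes with $v\cdot\nabla$ and tends strongly to the identity for $|\cdot|_\sigma$.

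For large $C$, the operator $-L+C\mathbf 1_{|v|\le C}$ is coercive both with and without the weight $\omega_q$. So a solution whose source has finite weighted norm coincides with the one constructed in the weighted space. This justifies the use of \eqref{wcoer}.

\subsection{Two one-dimensional inequalities}
\begin{lem}
Whenever the right sides are finite,
\begin{gather}
\int_0^1w^2d\vartheta-\Big(\int_0^1w\,d\vartheta\Big)^2\le\frac12\int_0^1\vartheta(1-\vartheta)|\p_\vartheta w|^2d\vartheta,\label{poincare}\\
\int\nu|V|^2dx_1\le C\int\big(\chi|V|^2+|\p_1V|^2\big)dx_1,\label{hardy}
\end{gather}
where $C$ is independent of $\delta$.
\end{lem}
\begin{proof}
Inequality \eqref{poincare} is from \cite{KV}. It holds because the Legendre operator $-\p_\vartheta\vartheta(1-\vartheta)\p_\vartheta$ has the eigenvalues $j(j+1)$, $j\ge0$. By scaling, \eqref{hardy} reduces to the case $\delta=1$. There it follows from Hardy's inequality $\int x^{-2}|V-V(0)|^2\le4\int|V'|^2$ and the bound $|V(0)|^2\le C\int_{-1}^1(|V|^2+|V'|^2)$.
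\end{proof}

\subsection{Local existence and nonnegativity}
\begin{lem}\label{local}
Consider either reference wave of Section 6. If $\|g(t_0)\|_{H^2}$ is smaller than an absolute constant, then the solution and the shift \eqref{shift} extend uniquely beyond $t_0$, for a time independent of $t_0$. Nonnegativity of $F$ is preserved.
\end{lem}
\begin{proof}
First freeze the shift at $X(t_0)$, and solve \eqref{g} with $\dot X=0$. Let $\mathcal X=C_tH^2\cap L^2_tH^2_\sigma$ on an interval of length at most one. By \eqref{coer}, the solution of $D_tg+v\cdot\nabla g-Lg=S$ satisfies
\[
\|g\|_{\mathcal X}\le C\big(\|g(t_0)\|_{H^2}+\|S\|_{L^2_tH^2_*}\big).
\]
By \eqref{tri} and \eqref{fhat},
\[
\|\Gamma(\hat f,g)\|_{L^2_tH^2_*}\le C\eta\|g\|_{\mathcal X},\qquad
\|\Gamma(g_1,g_2)\|_{L^2_tH^2_*}\le C\|g_1\|_{\mathcal X}\|g_2\|_{\mathcal X}.
\]
The residual is small in $L^2_tH^2_*$, so the contraction principle gives local existence and uniqueness. Once $F$ is known, \eqref{shift} is an ordinary differential equation with a Lipschitz right side. The shifted perturbation stays in $\mathcal X$ by \eqref{fhat}.

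In both applications $F$ differs from a nonnegative combination of local Maxwellians by $\sqrt\mu$ times a function with finite norms $\sup_t\|\cdot\|$ and $\int\|\cdot\|_\sigma^2dt$. So these norms are finite for $k=\mu^{-1/2}\max\{-F,0\}$. The operator $\Gamma_0(\sqrt\mu+f,\cdot)$ is local in $v$. Testing the equation with the negative part, and using \eqref{tri} and \eqref{coer}, gives
\[
\frac12\ddt\|k\|^2=\int\jb{\Gamma_0(\sqrt\mu+f,k),k}dx\le-(1-C\eta)\|k\|_\sigma^2+C\|k\|^2 .
\]
Hence $k$ vanishes if it vanishes at $t_0$.
\end{proof}

\end{document}
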